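\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mcE}{\mathcal{E}}
\newcommand{\Var}{\mathrm{var}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\trel}{t_{\rm rel}}

\title{Polynomial Mixing of the North-East Model at Criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\normalsize
We prove the first polynomial upper bound on the mixing time of the North-East model at its critical point. In this kinetically constrained spin model each site of $\Z^2$ is occupied or vacant, and a site is resampled at rate one, becoming occupied with probability $p$, provided its north and east neighbors are both vacant. The model jams when $p$ exceeds the threshold $p_c$ of oriented site percolation. We show that at $p_c$ the relaxation and mixing times of an $L\times L$ box are at most $L^{O(1)}$, and that they are at least $\Omega(L^{3/2})$. It follows that the infinite-volume relaxation time is bounded above and below by powers of $(p_c-p)^{-1}$, and that the critical autocorrelation function is bounded above and below by negative powers of time. Power laws of this kind were previously established for the analogous model on trees.
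\end{abstract}

\section{Introduction}

We study the \emph{North-East model}, a Markov chain on configurations of occupied and vacant sites of $\Z^2$. The \emph{parents} of a site $v$ are $v+(1,0)$ and $v+(0,1)$. Whenever both parents of $v$ are vacant, $v$ is resampled at rate one and becomes occupied with probability $p$. On a finite set $\Lambda$, all sites outside $\Lambda$ are kept vacant.

The stationary distribution is a product measure, so nothing happens to it as $p$ varies. The dynamics, however, has a phase transition. A site at the start of an infinite occupied north-east path can never be updated, and such paths exist when $p$ exceeds the critical probability $p_c$ of oriented site percolation. The relaxation time of a box is bounded for $p<p_c$ and exponential in the side length for $p>p_c$~\cite{cmrt08}. Our main result shows that at the critical point it is polynomial. (Relaxation and mixing times are defined in Section~\ref{sec:mc}.) \emph{Throughout, $C$ and $c$ are positive absolute constants whose values may change from line to line.}

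\begin{thm}\label{thm:upper}
For every $p\in[1/2,p_c]$, every $L\ge2$ and every $\Lambda\subseteq\{0,\dots,L-1\}^2$, the relaxation time and the mixing time of the North-East model on $\Lambda$ are at most $L^C$.
\end{thm}

Information travels at finite speed in this chain, which gives a linear lower bound on the mixing time. At criticality the chain is slower than that.

\begin{thm}\label{thm:lower}
At $p=p_c$, the relaxation time and the mixing time of the North-East model on $\{0,\dots,L-1\}^2$ are at least $cL^{3/2}$.
\end{thm}

These bounds give power laws in infinite volume. Let $\Phi(t)$ be the correlation between the states of the origin at times $0$ and $t$ in the stationary process on $\Z^2$.

\begin{thm}\label{thm:infinite}
For $p\in[1/2,p_c)$, the relaxation time of the North-East model on $\Z^2$ satisfies
\[
c\,(p_c-p)^{-3/2}\le \trel\le (p_c-p)^{-C}.
\]
At $p=p_c$, we have $c\,t^{-1/2}\le\Phi(t)\le C\,t^{-c}$ for all $t\ge1$.
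\end{thm}

We do not determine the exponents, and those in our upper bounds are not explicit.

\vspace{1mm}
\noindent{\bf Related work.}
The North-East model was introduced by Reiter, Mauch and J\"ackle~\cite{rmj} as a model of a blocking transition in a glassy system; see~\cite{ht} for an account of kinetically constrained models. Kordzakhia and Lalley~\cite{kl} studied its ergodic properties. Cancrini, Martinelli, Roberto and Toninelli~\cite{cmrt08} proved that the spectral gap is positive for all $p<p_c$, vanishes at $p_c$, and is exponentially small in the side length for $p>p_c$. Chleboun and Martinelli~\cite{cm} bounded the mixing time for fixed $p<p_c$ by $O(L\log L)$. None of these results gives a polynomial bound at or near $p_c$. As far as we know, the best upper bound at $p_c$ was the general one, $e^{O(L)}$.

The closest earlier result concerns the same dynamics on a rooted regular tree. There Cancrini, Martinelli, Roberto and Toninelli~\cite{cmrt15} proved that the relaxation time is polynomial in the depth at $p_c$ and polynomial in $(p_c-p)^{-1}$ below it. On a tree, different branches evolve independently. On $\Z^2$ occupied paths also spread sideways and merge, and controlling this is our main task. Theorems~\ref{thm:upper}--\ref{thm:infinite} establish the critical picture of~\cite{cmrt15} on the square lattice.

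Our approach starts from the work of Cannon, Levin and Stauffer~\cite{cls} on dyadic tilings. They resample half of a tiling whenever a bisector separates it from the other half. They show that this block dynamics has a constant spectral gap, and lose only that constant at each of logarithmically many scales. Bisection goes back to work on spin systems~\cite{martinelli}. It was adapted to constrained models in~\cite{cmrt08} and used for the critical Ising model by Lubetzky and Sly~\cite{ls}. Atypical configurations are a known obstacle to such recursions, and they led to a quasi-polynomial bound for critical random-cluster dynamics in~\cite{gl}.

The percolation input we need is a crossing estimate. Duminil-Copin, Tassion and Teixeira~\cite{dtt} proved a box-crossing property for critical oriented \emph{bond} percolation. We need part of it for \emph{site} percolation, so we include a proof, which borrows their reflection argument.

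\vspace{1mm}
\noindent{\bf Proof ideas.}
The role of the bisector in~\cite{cls} is played here by a horizontal layer that no occupied path crosses. To change a block whose occupied paths reach high above it, we first create such a layer just above the block. We then make the change, and finally restore the layer. Each of these three operations involves shorter paths than the original one, as in the classical paths for the East model~\cite{ad}. At criticality a layer of the right aspect ratio is uncrossed with constant probability, so each scale should cost a constant factor.

The difficulty is that the layer must be wide enough to catch every path leaving the block. This width is random and unbounded, and the cost is exponential in it. We therefore run the recursion on paths between configurations instead of on spectral gaps. We create each layer by only \emph{removing} occupied sites, so all the widths can be read from the initial configuration. With high probability they add up to $O(\log L)$ along every branch of the recursion. This gives a Poincar\'e inequality with a small error term. Because the constraint is oriented, that is enough to bound the mixing time from the worst starting state.

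For the lower bounds we use the height of an occupied cluster as a test function.

\section{Background}

\subsection{Oriented Percolation}

We turn the lattice by $45$ degrees. The site $(v_1,v_2)$ is in \emph{column} $x=v_1-v_2$ and \emph{row} $y=v_1+v_2$, and from now on we write it as $(x,y)$. Thus $x+y$ is even and the parents of $(x,y)$ are $(x\pm1,y+1)$. The model is invariant under reflection in any column and under translation by any $(x,y)$ with $x+y$ even. A \emph{path} is a sequence of sites, each a parent of the previous one. If two paths exchange their left-right order, they share a site.

We write $\omega_v=1$ if $v$ is occupied and $\omega_v=0$ otherwise. Let $q=1-p$, and let $\mu$ be the product measure of density $p$. A path is \emph{occupied} if all its sites are. Let $\theta_n=\theta_n(p)$ be the probability that an occupied path from a parent of the origin reaches row $n$. Then $p_c=\inf\{p:\lim_n\theta_n(p)>0\}$, and $1/2\le p_c<1$; see~\cite{durrett}. We always assume $1/2\le p\le p_c$, so $p$ and $q$ are bounded away from $0$.

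We use Harris's inequality, which says that decreasing events are positively correlated under $\mu$. It implies the \emph{square-root trick}: if a union of $N$ increasing events has probability at least $1-\varepsilon$, then one of them has probability at least $1-\varepsilon^{1/N}$. We also use the following standard consequence of~\cite{lss}.

\begin{prop}\label{prop:dep}
For every $R$ there is an $\varepsilon>0$ with the following property. Suppose each node $(g,l)$, $0\le l\le g$, is good with probability at least $1-\varepsilon$, and that sets of nodes at distance more than $R$ are independent. Then with positive probability there is an infinite sequence of good nodes that starts at $(0,0)$ and has steps $(g,l)\to(g+1,l)$ or $(g,l)\to(g+1,l+1)$.
\end{prop}

Let $\Lambda$ be finite, with all other sites vacant. For a row $b$, define the \emph{free set}
\[
F_b(\omega)=\{u\in\Lambda \text{ below row } b:\ \text{no occupied path from a parent of $u$ reaches row } b\}.
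\]

\begin{lem}\label{lem:free}
Every parent of a site of $F_b$ is in $F_b$ or is vacant. Under $\mu$, conditionally on $F_b$ and on the configuration outside $F_b$, the sites of $F_b$ are independently occupied with probability $p$.
\end{lem}
\begin{proof}
An occupied site outside $F_b$ and not above row $b$ starts an occupied path to row $b$. This gives the first statement. For the second, go down row by row from row $b$. Whether $u\in F_b$ is determined by which of its parents are occupied and outside $F_b$. Hence changing $\omega$ inside $F_b(\omega)$ does not change $F_b$.
\end{proof}

\begin{lem}\label{lem:thetalow}
For all $n\ge1$, $\theta_n(p_c)\ge(2n+2)^{-1/2}$.
\end{lem}
\begin{proof}
Let $e_m(p)$ be the expected number of sites of row $m$ reached by occupied paths from the parents of the origin. Then $e_{jm}\le e_m^j$. If $e_m(p_c)<1$, the same would hold at some $p>p_c$, which is impossible. So $e_{2n+1}(p_c)\ge1$. To reach a given site of row $2n+1$, there must be an occupied path through rows $1,\dots,n$ next to the origin, and one through rows $n+1,\dots,2n$ next to that site. These events are independent, and each has probability $\theta_n$. Therefore $1\le(2n+2)\theta_n(p_c)^2$.
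\end{proof}

\subsection{Markov Chains}\label{sec:mc}

All our chains run in continuous time. Consider a chain that is reversible with respect to $\mu$, with semigroup $P_t$ and Dirichlet form $\mcE$. Its \emph{relaxation time} is
\[
\trel=\sup_f\frac{\Var(f)}{\mcE(f)},
\]
where $f$ ranges over nonconstant functions of finitely many sites. For a finite chain, the \emph{mixing time} $\tmix$ is the least $t$ such that, from every starting state, the law at time $t$ is within total variation distance $1/4$ of $\mu$. The following bounds are standard consequences of the spectral theorem; see, e.g.,~\cite{lpw}:
\begin{equation}\label{eq:standard}
\trel\ln2\le\tmix,\qquad\qquad \mcE(P_tf)\le\Var(f)/t.
\end{equation}

\section{The North-East Chain $\M_\Lambda$}

The chain $\M_\Lambda$ on $\{0,1\}^\Lambda$ evolves as follows.
\begin{itemize}
\item Each $v\in\Lambda$ has an independent Poisson clock of rate one.
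\item A ring at $v$ is \emph{legal} if both parents of $v$ are vacant.
\item At a legal ring, $\omega_v$ is replaced by an independent Bernoulli($p$) variable. Other rings have no effect.
\end{itemize}
Let $c_v(\omega)$ be the indicator that both parents of $v$ are vacant. Let $\omega^{v,0}$ and $\omega^{v,1}$ be $\omega$ with $v$ made vacant and occupied, respectively, and put $\nabla_vf=\sqrt{pq}\,(f(\omega^{v,1})-f(\omega^{v,0}))$. The chain is reversible with respect to $\mu$, and
\begin{equation}\label{eq:dirichlet}
\mcE(f)=\sum_{v\in\Lambda}\E\big[c_v(\nabla_vf)^2\big]=q\sum_{v\in\Lambda}\E\big[c_v\,\omega_v\,(f(\omega)-f(\omega^{v,0}))^2\big].
\end{equation}

Let $\phi_{v,t}(\omega)$ be the probability, starting from $\omega$, that $v$ has no legal ring by time $t$. The rows above $v$ evolve autonomously, so $\phi_{v,t}$ depends only on those rows. With $\chi_v(\omega)=\omega_v-p$, it follows that
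\begin{equation}\label{eq:persist}
P_t\chi_v=\chi_v\,\phi_{v,t}.
\end{equation}
In particular $\Phi(t)=\E[\phi_{0,t}]$ on $\Z^2$. The next lemma uses orientation to reduce worst-case mixing to an estimate at stationarity. Arguments of this type appear in~\cite{cm}.

\begin{lem}\label{lem:rows}
Suppose $\Lambda$ lies in $r$ rows and $\E[\phi_{v,\tau}]\le1/(4|\Lambda|)$ for all $v\in\Lambda$. Then $\tmix\le r\tau$.
\end{lem}
\begin{proof}
Run a stationary copy and an arbitrary copy with the same clocks and Bernoulli variables. With probability at least $3/4$, for every $j$, every site in the $j$th row from the top has a legal ring in the stationary copy during $((j-1)\tau,j\tau]$. On this event, by induction on $j$, the copies agree on the top $j$ rows at all times from $j\tau$ on.
\end{proof}

\subsection{The Block Moves}\label{sec:block}

Let $h_k=2^k$, and let $w_k$ be the widths given by the next theorem. At \emph{level} $k$, \emph{layer} $i$ consists of the rows $ih_k\le y<(i+1)h_k$. \emph{Cell} $j$ of this layer consists of its sites with $jw_k\le x<(j+1)w_k$. A path is \emph{long} if it lies in one layer and visits either all $h_k$ rows of the layer or at least $w_k$ different columns.

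\begin{thm}\label{thm:crossing}
There are constants $c_0\in(0,1)$ and $K\in\mathbb N$, and powers of two $1=w_0\le w_1\le\cdots$, with $w_k\le2^{k+1}$ and $w_{k+K}\ge2w_k$, such that the following holds. For every $p\le p_c$ and every $k$, the union of two adjacent cells of a layer contains no long occupied path with probability at least $c_0$.
\end{thm}

We prove this in Section~\ref{sec:crossing}. An \emph{interval} $I$ is a set of consecutive cells of one layer, and $|I|$ is the number of these cells. Every long path has a long initial piece that visits at most $w_k$ columns, and so lies in two adjacent cells. By Harris's inequality,
\begin{equation}\label{eq:quiet}
\mu(I\text{ contains no long occupied path})\ge c_0^{|I|}.
\end{equation}
A cell that contains no long occupied path is a \emph{barrier}.

\begin{lem}\label{lem:confine}
Let cells $j_-<j_+$ of layer $i$ be barriers, and let $I$ consist of cells $j_--1,\dots,j_++1$ of layer $i+1$. Suppose an occupied path starts in layer $i$ strictly between the two barriers and reaches the top row of layer $i+1$. Then it has a long piece inside $I$.
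\end{lem}
\begin{proof}
While in layer $i$, the path cannot reach the outermost column of either barrier, since it would first have to cross that barrier. So it enters layer $i+1$ in one of the cells $j_-,\dots,j_+$. Its part in layer $i+1$ is long. The shortest long initial piece of this part visits at most $w_k$ columns, and therefore lies in $I$.
\end{proof}

The cells of different levels are nested. We can therefore fix a total order on $\Lambda$ in which the sites of each cell, of each level, are consecutive. A \emph{prefix} is an initial segment of this order. For configurations $\sigma,\sigma'$ and a prefix $P$, the \emph{hybrid} $[\sigma,\sigma']_P$ equals $\sigma'$ on $P$ and $\sigma$ elsewhere.

Our block move destroys the long paths in an interval by removing occupied sites.

\begin{lem}\label{lem:thin}
Let $I$ be an interval and $b$ a row above it. For a configuration $\sigma$, let $R=F_b(\sigma)\cap I$. There is a random map $\sigma\mapsto\zeta$ with the following properties.
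\begin{enumerate}
\item[(i)] We have $\zeta\le\sigma$, and $\zeta=\sigma$ outside $R$. The law of $\zeta$ on $I$ depends only on $\sigma$ in the layer of $I$ and above.
\item[(ii)] The set $R$ contains no long $\zeta$-occupied path.
\item[(iii)] If $\sigma$ has law $\mu$, then for every prefix $P$ the law of $[\sigma,\zeta]_P$ is at most $c_0^{-|I|}\mu$ pointwise.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mu_R$ be the product measure on $R$, and let $G$ be the event that $R$ contains no long occupied path. This event is decreasing, and $\mu_R(G)\ge c_0^{|I|}$ by~\eqref{eq:quiet}.

We use the usual sequential monotone coupling. Visit the sites of $R$ in order. At $u$, let $p_u$ be the $\mu_R$-probability that $u$ is occupied, given $G$ and given that the earlier sites have the values already assigned to $\zeta$. Since $G$ is decreasing, $p_u\le p$. Let $\zeta_u$ be $\sigma_u$ times an independent Bernoulli($p_u/p$) variable. The values assigned so far always remain compatible with $G$, so (i) and (ii) hold.

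For (iii), condition on $F_b$ and on the configuration outside $R$. By Lemma~\ref{lem:free}, $\sigma$ has law $\mu_R$ on $R$. The hybrid then has the marginal law of $\mu_R(\cdot\mid G)$ on $R\cap P$. Independently, it has the product law on $R\setminus P$. Its density with respect to $\mu_R$ is thus at most $1/\mu_R(G)$.
\end{proof}

\section{A polynomial upper bound on the mixing time of $\M_\Lambda$}

In this section $\Lambda$ is as in Theorem~\ref{thm:upper}, so it has at most $L^2$ sites and lies in $2L-1$ consecutive rows. We show that vacating a site, legally or not, can almost always be simulated by legal moves at polynomial cost.

\begin{thm}\label{thm:weak}
For every $v\in\Lambda$ and every $f:\{0,1\}^\Lambda\to[-1,1]$,
\[
\E\,\big|f(\omega)-f(\omega^{v,0})\big|\le 2L^{-7}+L^C\sqrt{\mcE(f)}.
\]
\end{thm}

Sample $\omega$ from $\mu$. For $k\ge0$ and $s\in\{2,3,4\}$, a \emph{$(k,s)$-task} is a triple $(Q,\sigma,\sigma')$ such that:
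\begin{itemize}
\item $Q$ is a cell of level $k$, in layer $i$, say;
\item $\sigma'\le\sigma\le\omega$, and $\sigma,\sigma'$ agree outside $Q$;
\item no $\sigma$-occupied path starting at a site where $\sigma$ and $\sigma'$ differ reaches row $(i+s)h_k-1$.
\end{itemize}
A cell of level $0$ has at most one site. So in a $(0,2)$-task, either $\sigma=\sigma'$ or they differ at one site whose parents are vacant. Such a task is a single legal move or no move at all. We replace every other task by \emph{children}, using one of two operations.

\vspace{1mm}
\noindent\emph{Splitting a $(k,2)$-task, $k\ge1$.}
Divide $Q$ into its $2w_k/w_{k-1}$ cells of level $k-1$, and pass from $\sigma$ to $\sigma'$ by changing these cells one at a time, in order. Each of these steps is a child.

\vspace{1mm}
\noindent\emph{Cutting a $(k,s)$-task, $s\in\{3,4\}$.}
Let $j_-$ and $j_+$ be the nearest cells strictly to the left and right of $Q$ that are barriers \emph{in $\omega$}. They exist because $\Lambda$ is finite. Let $I$ consist of cells $j_--1,\dots,j_++1$ of layer $i+1$, and let $b=(i+s)h_k-1$. Obtain $\zeta$ from $\sigma$ by Lemma~\ref{lem:thin}, using fresh randomness. Let $\zeta'$ equal $\sigma'$ on $Q$ and $\zeta$ elsewhere. There are $2|I|+1$ children:
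\begin{itemize}
\item the $|I|$ steps that pass from $\sigma$ to $\zeta$ by changing the cells of $I$ in order;
\item the \emph{middle child} $(Q,\zeta,\zeta')$;
\item the $|I|$ steps that pass from $\sigma'$ to $\zeta'$ by changing the cells of $I$ in order.
\end{itemize}

For both operations, the triangle inequality bounds $|f(\sigma)-f(\sigma')|$ by the sum of the same quantity over the children.

\begin{lem}\label{lem:children}
The children of a $(k,2)$-task are $(k-1,4)$-tasks. For $s\in\{3,4\}$, the children of a $(k,s)$-task are $(k,s-1)$-tasks.
\end{lem}
\begin{proof}
Every configuration in a child is at most $\sigma$, and every child only removes occupied sites. In a split, each smaller cell lies in a layer $i'\ge2i$ of level $k-1$, and $(i+2)h_k\le(i'+4)h_{k-1}$. This proves the first statement.

In a cut, the children other than the middle one change only sites of $F_b(\sigma)$ in layer $i+1$. No $\sigma$-occupied path from such a site reaches row $b=((i+1)+(s-1))h_k-1$, as required.

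For the middle child, take a $\zeta$-occupied path that starts at a changed site of $Q$. The path lies in $F_b(\sigma)$, because otherwise that site would start a $\sigma$-occupied path to row $b$. By Lemma~\ref{lem:thin}(ii), the path has no long piece in $I$. Since $\zeta\le\omega$, the cells $j_-$ and $j_+$ are barriers in $\zeta$. By Lemma~\ref{lem:confine}, the path does not reach row $(i+2)h_k-1$. So the middle child is a $(k,2)$-task, and hence also a $(k,s-1)$-task.
\end{proof}

From now on let $k$ be the least integer with $2^k\ge2L$. The level-$k$ cell containing $v$, together with $\omega$ and $\omega^{v,0}$, forms a $(k,4)$-task. Starting from this root, we obtain a tree of tasks whose leaves are $(0,2)$-tasks. Each branch from the root to a leaf has $k$ splits and $n=2(k+1)$ cuts.

The \emph{label} of a task lists the interval used at each cut above it and the child taken at each step. We consider all lists that are geometrically possible. For a label $a$, let $S(a)$ be the sum of $|I|$ over its intervals, and let $A_a$ be the event that $a$ occurs in the tree. This event depends only on $\omega$. On $A_a$, write $\sigma_a,\sigma'_a$ for the two configurations of the task.

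\begin{lem}\label{lem:density}
For every label $a$, prefix $P$ and configuration $\xi$,
\[
\Prob\big(A_a,\ [\sigma_a,\sigma_a']_P=\xi\big)\le q^{-1}c_0^{-S(a)}\mu(\xi).
\]
\end{lem}
\begin{proof}
We use induction down the tree. The hybrids of the root are $\omega$ and $\omega^{v,0}$, and both have law at most $\mu/q$. After a split, every hybrid of a child is a hybrid of its parent, because cells are consecutive in our order.

Now consider a cut of $(Q,\sigma,\sigma')$. The label of the child fixes $I$ and $b$. For suitable prefixes $P_1$ and $P_2$, any given hybrid of the child equals $[\sigma,\zeta]_{P_2}$ on $I$ and $[\sigma,\sigma']_{P_1}$ elsewhere. Let $T$ be the Markov kernel that applies the map of Lemma~\ref{lem:thin} and keeps only the changes in $P_2$. The configurations $\sigma$ and $[\sigma,\sigma']_{P_1}$ agree in the layer of $I$ and above. So by Lemma~\ref{lem:thin}(i), given $\omega$ and all earlier randomness, the child's hybrid has law $T([\sigma,\sigma']_{P_1},\cdot)$. The child's event is contained in the parent's, and $\mu T\le c_0^{-|I|}\mu$ by Lemma~\ref{lem:thin}(iii). This completes the induction.
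\end{proof}

We next count the leaves and show that large values of $S(a)$ are unlikely.

\begin{lem}\label{lem:labels}
There are constants $\gamma>0$ and $C_1$ such that $\Prob(A_a)\le C_1^ke^{-2\gamma S(a)}$ for every leaf label $a$, and
\[
\sum_{\text{leaf labels }a}e^{-\gamma S(a)}\le C_1^k.
\]
\end{lem}
\begin{proof}
Fix a leaf label. Let $Q_m$ and $I_m$ be the cell and the interval of its $m$th cut, and let $d_m$ be the width of a cell at that cut. Let $J_m$ be the set of columns spanned by $I_m$, and put $H_m=\bigcup_{l\ge m}J_l$ and $H_{n+1}=\emptyset$. The columns of $Q_{m+1}$ belong to both $J_m$ and $J_{m+1}$, so each $H_m$ is a set of consecutive columns.

Consider the $|I_m|$ cells directly below $I_m$. Five of them are $Q_m$, the two barriers, and the two cells beyond the barriers. On $A_a$, each of the others contains a long $\omega$-occupied path. Let $n_m$ be the number of these other cells that have no column in $H_{m+1}$. The cells counted by $n_1,\dots,n_n$ are determined by $a$, and no two of them share a column. By independence and Theorem~\ref{thm:crossing},
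\begin{equation}\label{eq:indep}
\Prob(A_a)\le(1-c_0)^{n_1+\dots+n_n}.
\end{equation}

At most two of the cells below $I_m$ have columns both inside and outside $H_{m+1}$. Hence $|H_m|\le|H_{m+1}|+(n_m+7)d_m$, and so
\[
|I_m|\,d_m\le|H_m|\le\sum_{l\ge m}(n_l+7)\,d_l.
\]
There are two cuts per level, and the width at least doubles every $K$ levels. Therefore $\sum_{m\le l}d_l/d_m\le4K$, and
\[
S(a)\le\sum_{l}(n_l+7)\sum_{m\le l}\frac{d_l}{d_m}\le4K\Big(7n+\sum_ln_l\Big).
\]
Together with~\eqref{eq:indep}, this gives the first bound, with $e^{-2\gamma}=(1-c_0)^{1/(4K)}$.

At a cut there are at most $r$ possible intervals with $r$ cells, and each gives $2r+1$ children. Along a branch, the splits give $2^kw_k\le2\cdot4^k$ choices in total. So the sum in the second bound is at most $2\cdot4^k\big(\sum_{r\ge1}r(2r+1)e^{-\gamma r}\big)^n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
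Let $S_0=C_2k$ for a large constant $C_2$. By Lemma~\ref{lem:labels}, the probability that the tree has a leaf with $S(a)>S_0$ is at most $C_1^{2k}e^{-\gamma S_0}\le L^{-7}$. If there is no such leaf, then
\[
|f(\omega)-f(\omega^{v,0})|\le\sum_{a:\,S(a)\le S_0}\mathbf 1_{A_a}\,|f(\sigma_a)-f(\sigma'_a)|,
\]
where the sum is over leaf labels. A leaf either changes nothing or legally vacates a site $u$ that is determined by $a$. By Lemma~\ref{lem:density}, the Cauchy--Schwarz inequality and~\eqref{eq:dirichlet}, the expectation of the term indexed by $a$ is at most
\[
q^{-1}c_0^{-S_0}\,\E\big[c_u\,\omega_u\,|f(\omega)-f(\omega^{u,0})|\big]\le q^{-3/2}c_0^{-S_0}\sqrt{\mcE(f)}.
\]
By Lemma~\ref{lem:labels} there are at most $C_1^ke^{\gamma S_0}$ terms. Since $k=O(\log L)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Apply Theorem~\ref{thm:weak} to $f=P_\tau\chi_v$. By~\eqref{eq:persist}, $f(\omega)-f(\omega^{v,0})=\omega_v\,\phi_{v,\tau}(\omega)$. By~\eqref{eq:standard}, $\mcE(f)\le1/\tau$. Hence
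\[
p\,\E[\phi_{v,\tau}]\le2L^{-7}+L^C\tau^{-1/2}.
\]
Since $p\ge1/2$, we get $\E[\phi_{v,\tau}]\le1/(4L^2)$ for $\tau=256L^{2C+4}$. Lemma~\ref{lem:rows} gives $\tmix\le2L\tau$, and~\eqref{eq:standard} then bounds $\trel$.
\end{proof}

\section{Upper bounds in infinite volume}

Here we prove the two upper bounds in Theorem~\ref{thm:infinite}. We first show that the correlation length is polynomial in $(p_c-p)^{-1}$. The second part of the next lemma is the argument of Duminil-Copin and Tassion~\cite{dct}.

\begin{lem}\label{lem:theta}
We have $\theta_n(p_c)\le Cn^{-c}$. For every $p<p_c$ there is an $\ell\le(p_c-p)^{-C}$ such that $4(\ell+1)^2\theta_\ell(p)\le1$.
\end{lem}
\begin{proof}
At level $k\ge2K$, let $G_k$ be the event that cells $-2$ and $1$ of layer $0$ are barriers and that cells $-3,\dots,2$ of layer $1$ contain no long occupied path. By~\eqref{eq:quiet}, $\mu(G_k)\ge c_0^8$. By Lemma~\ref{lem:confine}, on $G_k$ no occupied path from a parent of the origin reaches row $2h_k$. The event $G_k$ depends only on sites of $[-3w_k,3w_k)\times[0,2h_k)$ outside $[-w_k,w_k)\times[0,h_k)$. As $w_{k+2K}\ge4w_k$, the events $G_{2K},G_{4K},\dots$ are independent. This proves the first statement.

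Now let $\delta=p_c-p$, and choose $n\le\delta^{-C}$ with $\theta_n(p_c)\le\delta/4$. Let $W$ be a finite set in rows $0,\dots,n-1$ that contains the origin. Let $\psi_p(W)$ be the expected number of sites $u\notin W$ for which there is a path from the origin to $u$ whose intermediate sites are occupied and in $W$. Splitting a path at its first exit from $W$ gives $\theta_{m+n}\le\psi_p(W)\theta_m$.

Let $F_n$ be the free set within the sites of rows $0,\dots,n$ that can be reached from the origin by a path. If $F_n=W$ contains the origin, then each site $u$ counted above is pivotal for the event defining $\theta_n$. Russo's formula and Lemma~\ref{lem:free} therefore give
\[
\theta_n'(p)\ge(1-\theta_n(p))\inf_W\psi_p(W).
\]
If the infimum were at least $1/2$ at $p$, it would be at least $1/2$ on all of $[p,p_c]$, and we would get $\theta_n(p_c)\ge3\delta/8$. So $\psi_p(W)<1/2$ for some $W$, and $\theta_{jn}(p)\le2^{-j}$ for all $j$. We take $\ell=20n^2$.
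\end{proof}

Let $U_v$ be the set of sites that can be reached from $v$ by a path of at most $\ell$ steps, including $v$. Let $\tilde c_v$ be the indicator that no occupied path from a parent of $v$ reaches the top row of $U_v$. Equivalently, $v$ belongs to the free set $F$ of $U_v$ for that row.

Condition on $F$ and on the configuration outside $F$. By Lemma~\ref{lem:free}, the dynamics inside $F$ is exactly $\M_F$. If $v\in F$, the conditional mean of $(\nabla_vf)^2$ is at most the conditional variance of $f$. So Theorem~\ref{thm:upper} gives
\begin{equation}\label{eq:local}
\E\big[\tilde c_v(\nabla_vf)^2\big]\le(\ell+1)^C\sum_{u\in U_v}\E\big[c_u(\nabla_uf)^2\big].
\end{equation}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:infinite}]
Let $p<p_c$ and take $\ell$ from Lemma~\ref{lem:theta}. We follow the constrained Poincar\'e inequality of Martinelli and Toninelli~\cite{mt}. Order $\Z^2$ with higher rows first, and let $\E_{<v}$ integrate out all sites before $v$. Let $f$ depend on finitely many sites, and let $\hat f(X)$ be its coefficients in the orthonormal basis $\prod_{u\in X}(\chi_u/\sqrt{pq})$. Grouping the sets $X$ by their first element gives
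\[
\Var(f)=\sum_v\E\big[(\E_{<v}\nabla_vf)^2\big].
\]

Write $\nabla_vf=\tilde c_v\nabla_vf+(1-\tilde c_v)\nabla_vf$. Let $f_v$ be $f$ with the sites before $v$ and outside $U_v$ integrated out. The function $1-\tilde c_v$ has mean $\theta_\ell$ and depends only on $U_v\setminus\{v\}$. By the Cauchy--Schwarz inequality,
\[
\Var(f)\le2\sum_v\E\big[\tilde c_v(\nabla_vf)^2\big]+2\theta_\ell\sum_v\E\big[(\nabla_vf_v)^2\big].
\]
The term $\hat f(X)^2$ appears in $\E[(\nabla_vf_v)^2]$ only if the first element of $X$ lies in $U_v$. This happens for at most $(\ell+1)^2$ sites $v$. So the last term above is at most $2\theta_\ell(\ell+1)^2\Var(f)\le\Var(f)/2$. By~\eqref{eq:local}, $\Var(f)\le4(\ell+1)^{C+2}\mcE(f)$, which bounds $\trel$.

Now let $p=p_c$ and let $\ell$ be arbitrary. Apply~\eqref{eq:local} at the origin to $f=P_t\chi_0$, for which $\nabla_0f=\sqrt{pq}\,\phi_{0,t}$ and $\mcE(f)\le1/t$. This gives
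\[
\Phi(t)\le\theta_\ell+\E\big[\tilde c_0\,\phi_{0,t}^2\big]^{1/2}\le C\ell^{-c}+(\ell+1)^Ct^{-1/2}.
\]
Taking $\ell$ to be a small power of $t$ completes the proof.
\end{proof}

\section{Lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower} and of the lower bounds in Theorem~\ref{thm:infinite}]
Let $f(\omega)\in\{0,\dots,n\}$ be the highest row, capped at $n$, that is reached by an occupied path from a parent of the origin. Set $f=0$ if both parents are vacant. Then $f=0$ with probability $q^2$ and $f=n$ with probability $\theta_n$, so $\Var(f)\ge q^2\theta_nn^2$.

Legally vacating a site lowers $f$ by at most $1$. It lowers $f$ only if that site is the unique reached site in row $f(\omega)$. By~\eqref{eq:dirichlet}, $\mcE(f)\le1$, and therefore
\begin{equation}\label{eq:lower}
\trel\ge q^2\theta_n\,n^2.
\end{equation}
For the box of side $L$ we may take $n=L-1$. Then Lemma~\ref{lem:thetalow} and~\eqref{eq:standard} prove Theorem~\ref{thm:lower}.

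For $p<p_c$, obtain $\mu$ by keeping each occupied site of a critical configuration with probability $p/p_c$. This shows that $\theta_n(p)\ge(p/p_c)^n\theta_n(p_c)$. With $n=\lceil1/(p_c-p)\rceil$, the bound~\eqref{eq:lower} gives $\trel\ge c(p_c-p)^{-3/2}$.

Finally, let $p=p_c$ and $n=\lceil2t\rceil$. Suppose the initial configuration has an occupied path $u_1,\dots,u_n$ from a parent of the origin, and fix one such path. Before the origin has a legal ring, the clocks at $u_n,\dots,u_1$ must ring in this order. The probability that this happens by time $t$ is at most $t/n\le1/2$. Hence $\Phi(t)\ge\theta_n/2\ge ct^{-1/2}$.
\end{proof}

\section{The crossing estimate}\label{sec:crossing}

It remains to prove Theorem~\ref{thm:crossing}. By monotonicity we may assume $p=p_c$. Consider the box $[0,m]\times[0,n]$. Let $V(m,n)$ be the probability that it contains an occupied path from row $0$ to row $n$. Let $H(m,n)$ be the probability that it contains an occupied path from column $0$ to column $m$.

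We twice use the following principle. Assign to each node of Proposition~\ref{prop:dep} an event, using translates and reflections of finitely many local events, with a given range of dependence $R$. Suppose an infinite sequence of good nodes forces an infinite occupied path. Then these events cannot all have probability greater than $1-\varepsilon(R)$ at $p_c$. If they did, by continuity they would also do so at some $p<p_c$, where there is no infinite occupied path.

\begin{lem}\label{lem:hard}
There is an $\varepsilon_0>0$ such that $\min\{V(m,3n),H(3m,n)\}\le1-\varepsilon_0$ for all positive even $m$ and $n$.
\end{lem}
\begin{proof}
Place node $(g,l)$ at $(x,y)=(2m(2l-g),2ng)$. Call it good if the following three occupied paths exist:
\begin{itemize}
\item a vertical crossing of $[x,x+m]\times[y,y+3n]$;
\item a rightward crossing of $[x,x+3m]\times[y+2n,y+3n]$;
\item a leftward crossing of $[x-2m,x+m]\times[y+2n,y+3n]$.
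\end{itemize}
Each horizontal crossing first meets the vertical crossing of its own node. It then meets the vertical crossing of the next node on that side, if that node is good. The range of dependence is bounded, so the principle applies.
\end{proof}

\begin{lem}\label{lem:double}
For every $\varepsilon>0$ there is an $\varepsilon'>0$ such that, for all $m\ge1$ and all positive even $n$, if $V(m,2n)\le1-\varepsilon$ then $V(2m,2n)\le1-\varepsilon'$.
\end{lem}
\begin{proof}
Suppose not. Then along some sequence of pairs $(m,n)$ we have $V(m,2n)\le1-\varepsilon$ and $V(2m,2n)\to1$. Call an event \emph{likely} if its probability tends to $1$ along this sequence. Since $V(2m,2n)\le1-q^{2m+1}$, we have $m\to\infty$. Put $u=2\lfloor m/2000\rfloor$.

Classify the vertical crossings of $[0,2m]\times[0,2n]$ by six numbers, each rounded to the nearest multiple of $u$. These are the columns in rows $0$ and $n$, and the least and greatest columns visited by each half of the path. The number of classes is bounded. By the square-root trick and a translation, there are multiples $z$ and $a_1,b_1,a_2,b_2\ge0$ of $u$ for which it is likely that there is an occupied path from row $0$ to row $2n$ such that, up to errors of at most $u$:
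\begin{itemize}
\item it is in column $0$ in row $0$, and in column $z$ in row $n$;
\item the extreme columns of its first half are $-a_1$ and $b_1$;
\item the extreme columns of its second half are $z-a_2$ and $z+b_2$.
\end{itemize}
We call such a path a \emph{stem} centered at $0$. Let $\rho=\max\{a_1+b_1,a_2+b_2\}$. If $\rho<m/4$ along a subsequence, then all stems fit in a fixed box of width $m$, contradicting $V(m,2n)\le1-\varepsilon$. So we may assume $\rho\ge m/4\ge250u$.

A \emph{sweep} centered at $0$ is an occupied path in $[-3m,3m]\times[0,n]$ that starts in row $0$ with $|x|\le u$ and reaches a column $x\ge0.6\rho$.

\begin{claim}
It is likely that there is a sweep.
\end{claim}
\begin{proof}[Proof of claim]
Take the half of the stem that attains $\rho$, and translate it to start in row $0$ with $|x|\le u$. Its extreme columns are within $u$ of $-a$ and $b$, where $a+b=\rho$. If $\max\{a,b\}\ge2\rho/3$, then this path or its reflection gives a sweep.

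Otherwise let $d=\rho-2u$. The path stays in $|x|<d$, and it crosses a fixed strip of width $d$ in one of the two directions. Using the square-root trick and symmetry, we see that both of the following events are likely:
\begin{itemize}
\item $Y$: an occupied path starts in row $0$ with $|x|\le u$ and reaches row $n$ within $|x|<d$;
\item $Z$: an occupied path crosses $[0,d]\times[0,n]$ from column $0$ to column $d$.
\end{itemize}

We combine them by reflection, as in~\cite{dtt}. Consider the crossings in $Z$ that touch column $0$ only at their start and column $d$ only at their end. View such a crossing $\pi$ as a function $\pi(y)$ of the row, equal to $-\infty$ before its start and $+\infty$ after its end. The pointwise minimum of two occupied crossings is again one. So on $Z$ there is a least occupied crossing $\Pi$. The event $\{\Pi=\pi\}$ depends only on sites with $0\le x\le\pi(y)$. It is thus independent of the configuration in the symmetric region
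\[
D=\{(x,y):\ |x|\le d,\ 0\le y\le n,\ |x|>\pi(y)\}.
\]
A path realizing $Y$ cannot stay in $D$. By parity, its first site outside $D$ lies on $\pi$ or on the reflection of $\pi$.

Let $Y_\pi$ be the event that some path from row $0$, $|x|\le u$, ends on $\pi$ and has all its other sites occupied and in $D$. The union of $Y_\pi$ and its reflection contains $Y$. By Harris's inequality, $\mu(Y_\pi)\ge1-(1-\mu(Y))^{1/2}$. On $Y_\pi\cap\{\Pi=\pi\}$ there is a sweep, since $d\ge0.6\rho$. Summing over $\pi$, we find that a sweep exists with probability at least $\mu(Z)\big(1-(1-\mu(Y))^{1/2}\big)$.
\end{proof}

We now use sweeps to join stems. Consider a stem, possibly translated or reflected, whose middle site is within $u$ of column $x_0$. In at least one direction its second half goes no further than $\rho/2+u$ from $x_0$. Say this direction is the right; the other case is symmetric.

In the row of the middle site, start a new stem centered at $x_0+3u$ or $x_0+6u$. Reflect it if necessary, so that its first half goes at most $\rho/2+u$ to the right of its center. In the same row, start a sweep centered at $x_0-3u$. In this row the sweep, the old stem and the new stem appear in this order from left to right. The sweep ends to the right of both stems, because $0.6\rho-3u>\rho/2+7u$. So it meets both.

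If the sweep meets the old stem no later than the new one, it joins the old stem to the new one. Otherwise the two stems have already exchanged order, and so have met. In both cases an occupied path leads from the middle of the old stem to the middle of the new one.

The reflections in this step are determined by the orientation of the old stem, and its two possible shifts differ by $3u$. We can therefore give node $(g,l)$ a stem that starts in row $gn$ and is centered at $x_g+3ul$. The orientations and the numbers $x_g$ are deterministic and depend only on $g$, and $|x_{g+1}-x_g|\le Cm$. Call a node good if its stem and the corresponding sweep both exist. This event is likely. Since $m/u$ is bounded, so is the range of dependence. This contradicts the principle above.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
For $k<5$ put $w_k=1$. Two such cells are entirely vacant with probability at least $q^{32}$.

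For $k\ge5$, write $h=h_k$, and let $m_k$ be the least positive even integer with $V(m_k,h/2)\ge1/2$. This integer exists because disjoint boxes are crossed independently, and it is nondecreasing in $k$. For every fixed integer $r$ there is an $\varepsilon_r>0$ such that
\begin{equation}\label{eq:vertical}
V(rm_k,h/2)\le1-\varepsilon_r\qquad\text{for all }k\ge5.
\end{equation}
Indeed, if $m_k=2$ it is enough that the bottom row be vacant. Otherwise $V(m_k-2,h/2)<1/2$ and $m_k\le2(m_k-2)$, and we apply Lemma~\ref{lem:double} a bounded number of times.

Fix $j$ with $2^{-j}<\varepsilon_0$, and let $m'=j(m_k+2)$. A box of width $m'$ contains $j$ disjoint boxes of width $m_k$, so $V(m',3h/8)\ge1-2^{-j}$. By Lemma~\ref{lem:hard},
\begin{equation}\label{eq:horizontal}
H(3m',h/8)\le1-\varepsilon_0.
\end{equation}
Let $w_k$ be the smaller of $2^{k+1}$ and the least power of two that is at least $130jm_k$. These widths are nondecreasing.

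Consider two adjacent cells. Since $w_k\le260jm_k$, the bound~\eqref{eq:vertical} shows that with probability bounded below, no occupied path in these cells visits all $h$ rows. If $w_k=2^{k+1}$, no path in a layer can visit $w_k$ columns, so this is all we need.

Otherwise $w_k-1\ge64m'$. A path in the two cells that visits $w_k$ columns then has horizontal range at least $4m'$ within one of $16$ slabs of height $h/16$. So it crosses, in one of the two directions, a box $[x,x+3m']\times[y,y+h/8]$ with $x\in m'\Z$ and $y\in(h/16)\Z$. Only a bounded number of these boxes meet the two cells. By~\eqref{eq:vertical}, \eqref{eq:horizontal} and Harris's inequality, with probability at least some $c_0>0$ the two cells contain no long occupied path.

Finally, we check that the widths grow. Using~\eqref{eq:vertical} in disjoint slabs,
\[
V(2m_k,2^Kh/2)\le(1-\varepsilon_2)^{2^{K-1}}<1/2
\]
for a large constant $K\ge5$. Hence $m_{k+K}>2m_k$, and so $w_{k+K}\ge2w_k$, for $k\ge5$. The last inequality also holds for $k<5$, because $w_5\ge2$.
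\end{proof}

\end{document}
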